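# Counting Knapsack Solutions Deterministically in Õ(n + 1/ε) Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ nonnegative integer weights and a capacity $T$, we approximate the number of subsets of weight at most $T$ within a factor $1\pm\varepsilon$. The algorithm is deterministic and runs in time $(n+1/\varepsilon)\log^{O(1)}(nT/\varepsilon)$. Its main tool is a deterministic method that recovers a distribution function to additive error $\delta$ from $\tilde O(1/\delta)$ adaptively chosen Fourier samples.

## 1. Introduction

For weights $w_1,\dots,w_n$, write $w(I)=\sum_{i\in I}w_i$ and
$$Z(x)=|\{I\subseteq[n]: w(I)\le x\}|.$$
The problem #Knapsack asks for $Z(T)$. Jin and Wu [JW] compute $Z(T)$ modulo a prime in $\tilde O(n+T)$ time by taking the logarithm of its generating function. This also gives a randomized algorithm for Subset Sum.

The $\tilde O(n+T)$ bound for Subset Sum has since been made deterministic [Cha], and the problem can now be solved in time almost linear in $n$ plus the largest weight [JM, CMZ]. We address the count itself. It is #P-hard, so the goal is a $(1\pm\varepsilon)$-approximation whose running time does not grow polynomially with $T$.

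| Reference | Time | Type |
|---|---|---|
| Dyer [Dye] | $\tilde O(n^{2.5}+n^2/\varepsilon^2)$ | randomized |
| Gopalan et al. [G+] | $\tilde O(n^3/\varepsilon)$ | deterministic |
| Gawrychowski, Markin, Weimann [GMW] | $\tilde O(n^{2.5}/\varepsilon^{1.5})$ | deterministic |
| Feng, Jin [FJ] | $\tilde O(n^{1.5}/\varepsilon^2)$ | randomized |
| Jin, Park, Saha [JPS] | $\tilde O(n^{2.4}/\varepsilon^{1.4})$ | deterministic |

The paper [JPS] asks whether deterministic subquadratic time is possible. Chen, Ma, Mao and Zhang [CMMZ] report that Jin, Park and Saha have also obtained time $\tilde O(n/\varepsilon^2)$, and they announce an almost-linear-time scheme of their own. I had access only to an excerpt of [CMMZ], so I cannot state its exact bound or say whether these last two algorithms are deterministic.

**Theorem 1.** There is a deterministic algorithm that, given nonnegative integers $w_1,\dots,w_n\le T$ and $\varepsilon\in(0,1/2)$, outputs a floating-point number in $(1\pm\varepsilon)Z(T)$ in time
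$$(n+1/\varepsilon)\cdot\log^{O(1)}(nT/\varepsilon).$$

This is the Jin–Wu running time with $1/\varepsilon$ in place of $T$. The terms $n$ and $1/\varepsilon$ are added rather than multiplied, no randomness is used, and the overhead is polylogarithmic rather than merely subpolynomial.

For weights of $\log^{O(1)}(n/\varepsilon)$ bits, which includes the word-RAM model of [FJ], the theorem improves every explicit approximation bound quoted above. Those bounds count arithmetic operations independently of $T$, whereas ours has a polynomial factor in $\log T$. For very long weights they are incomparable. We do not optimize the logarithmic factors or prove that the dependence on $\varepsilon$ is optimal.

**Outline.** Section 3 recovers distribution functions from Fourier samples with additive error. This is not enough by itself, because barely infeasible sets can outnumber the feasible ones by a polynomial factor. We therefore split the items into two parts.

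- From the *rare* part, a typical solution uses only polylogarithmically many items. Section 4 counts such subsets with relative error.
- For the *bulk*, Section 5 gives Fourier access to the distribution of the weight inside a narrow window.

Section 6 constructs the split and a scale $g$ such that $Z(T+g)=O(Z(T))$ and few windows of width $g$ matter. Section 7 combines the parts. Sections 4 and 5 both use the logarithm-and-exponential method of [JW].

## 2. Conventions

We remove zero weights, each of which doubles the count. Put $W=\sum_i w_i$. We assume $2\le T<W$, since the other cases are trivial.

Let $\ell=\log_2(nT/\varepsilon)$. The word *polylog* means $\ell^{O(1)}$, and $\tilde O$ hides a polylog factor. A number is *short* if it is a rational with polylog bits. An error is *negligible* if, for any prescribed $Q=\mathrm{polylog}$, it can be made at most $2^{-Q}$ at the cost of a polylog factor in time.

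Real arithmetic uses polylog bits. Our numerical steps are sums, FFTs, Taylor expansions, and recurrences of polylog length, on numbers of size at most $2^{\mathrm{polylog}}$. Their rounding errors are therefore negligible. Accuracy parameters $\delta$ lie in $[2^{-\mathrm{polylog}},1/2]$.

A *measure* is a nonnegative function $\nu$ on $\mathbb Z$ whose total mass $\|\nu\|$ and support are bounded by $2^{\mathrm{polylog}}$. We write
$$e(t)=e^{2\pi it},\qquad \hat\nu(t)=\sum_y\nu(y)e(ty),\qquad \nu^{\le}(x)=\sum_{y\le x}\nu(y).$$
The unit mass at $y$ is $\mathbf 1_y$. The representative of $t$ modulo 1 in $[-1/2,1/2)$ is $\langle t\rangle$. For a set $A$ of items, $Z_A(x)$ counts the subsets of $A$ of weight at most $x$.

## 3. Distribution functions from Fourier samples

Call $\nu$ **accessible at cost $\kappa$** if, for any short $\theta$, short $h>0$ and integer $N$, the values
$$\hat\nu(\langle k\theta\rangle/h),\qquad |k|\le N,$$
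can be computed with negligible error in time $\tilde O(\kappa+N)$.

We first record a form of the nonuniform FFT, using the Taylor method of [AD].

**Lemma 2.** The following can be done with negligible error in time $\tilde O(m+N)$, for short data.

1. Evaluate $\sum_{j=1}^m c_je(y_jt)$ at all points $t=\langle k\theta\rangle/h$ with $|k|\le N$.
2. Evaluate $\sum_{|k|\le N}c_ke(kt)$ at $m$ given points.

*Proof.* Let $N'\in[N,2N)$ be a power of two. Write $y_j/h=a_j+b_j$ and $\theta a_j=(d_j+f_j)/N'$, with $a_j,d_j\in\mathbb Z$ and $b_j,f_j\in[0,1)$. Then
$$e(y_j\langle k\theta\rangle/h)=e(kd_j/N')\,e(f_jk/N')\,e(b_j\langle k\theta\rangle).$$
The last two factors have bounded arguments, so polylog Taylor terms suffice for each. Every resulting term is a function of $j$ times a function of $k$ times $e(kd_j/N')$. It can be summed over $j$, for all $k$, by one FFT.

For part 2, write each point as $(d+f)/N'$ and expand $e(fk/N')$ in the same way. ∎

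The next lemma is the derandomization. Earlier methods for related tasks build a hashing modulus one prime at a time and lose a subpolynomial factor [CL, FJX]. We instead build a frequency as a sum of fractions with small denominators, guided by a pessimistic estimator [Rag]. The estimator loses only a constant factor in total.

**Lemma 3 (point masses).** Let $N\ge2$ and $\tau\ge2^{-\mathrm{polylog}}$. Suppose that for every short $\theta$, the values $\hat\nu(k\theta)$ for $|k|<N$ can be computed within $\tau$ in time $\tilde O(\kappa+N)$. Given a set $X$ of short integers, we can deterministically estimate every $\nu(x)$, $x\in X$, within
$$6\|\nu\|/N+O(\tau\log N)$$
in time $\tilde O(\kappa+N+|X|)$.

*Proof.* Assume first that the samples are exact. Let $U\ge N$ bound $|y-x|$ for all $x\in X$ and $y\in\operatorname{supp}\nu$. Put $s=\lceil\log_2N\rceil+3$ and $\eta=1/s$.

Define a random fraction $\alpha=v/r$, where $r$ is uniform among the first $\lceil s\log_2U\rceil$ primes and $v$ is uniform modulo $r$. It has only polylog outcomes. For integers $d$ put
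$$\omega(d)=\mathbb E\,e(d\alpha)=\Pr[r\mid d].$$
Then $\omega(d)\le\eta$ for $0<|d|\le U$.

*The kernels.* Start from the normalized Fejér kernel
$$F_0(t)=\Big|\frac1N\sum_{k=0}^{N-1}e(kt)\Big|^2=\sum_{|k|<N}c_ke(kt),\qquad c_k=\frac{N-|k|}{N^2}.$$
Define
$$F_j(t)=\mathbb E\,F_{j-1}(t+\alpha)+\eta F_{j-1}(t)=\sum_{|k|<N}c_k(\omega(k)+\eta)^je(kt).$$
All these functions are nonnegative. Since $c_0=1/N$ and $\sum_kc_k=1$,
$$F_s(t)\le(1+\eta)^s/N+(2\eta)^s\le3/N.\tag{1}$$

Condition on $r$. If $r\nmid d$, then $d\alpha$ and $\alpha$ have the same law modulo 1. If $r\mid d$, then $d\alpha$ is an integer. By nonnegativity,
$$\mathbb E\,F_{j-1}(t+d\alpha)\le F_j(t)\qquad(0<|d|\le U).\tag{2}$$

*The estimator.* Let
$$A_j(x,\theta)=\sum_y\nu(y)F_j((y-x)\theta)=\sum_{|k|<N}c_k(\omega(k)+\eta)^j\hat\nu(k\theta)e(-kx\theta).$$
Lemma 2 computes this for all $x\in X$ in time $\tilde O(\kappa+N+|X|)$. The contribution of the terms $y\ne x$ is
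$$E_j(x,\theta)=A_j(x,\theta)-\nu(x)F_j(0)\ge0.$$
We cannot compute $E_j$, but it differs from $A_j$ by a quantity independent of $\theta$.

Set $\theta_s=0$. For $j=s,\dots,1$, and for every outcome $\alpha$, compute
$$\Delta_j(x,\alpha)=A_{j-1}(x,\theta_j+\alpha)-\mathbb E_{\alpha'}A_{j-1}(x,\theta_j+\alpha').$$
Choose $\alpha_j$ minimizing $\sum_{x\in X}\Delta_j(x,\alpha)$, and set $\theta_{j-1}=\theta_j+\alpha_j$. The minimum is at most zero because the mean is zero. All the $\theta_j$ are short.

Replacing $A$ by $E$ does not change $\Delta_j$. Hence (2) gives
$$E_{j-1}(x,\theta_{j-1})\le E_j(x,\theta_j)+\Delta_j(x,\alpha_j).$$
Summing over $j$ and using (1) and $F_0(0)=1$,
$$0\le A_0(x,\theta_0)-\nu(x)\le C(x):=3\|\nu\|/N+\sum_j\Delta_j(x,\alpha_j).$$

The numbers $C(x)$ are computable and nonnegative, and their average is at most $3\|\nu\|/N$. So the $\lceil|X|/2\rceil$ smallest are at most $6\|\nu\|/N$. Output $A_0(x,\theta_0)$ for those $x$, and repeat on the rest. There are $O(\log(2|X|))$ rounds.

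With inexact samples, each $A_j$ has error $O(\tau)$, because its coefficients $c_k(\omega(k)+\eta)^j$ sum to at most 3. Making both selections from computed values therefore adds $O(s\tau)$ to the bound. ∎

**Theorem 4 (distribution functions).** If $\nu$ is accessible at cost $\kappa$, then in time $\tilde O(\kappa+1/\delta)$ we can deterministically compute a measure $\nu'$ with $O(1/\delta)$ atoms such that
$$\sup_x|(\nu')^{\le}(x)-\nu^{\le}(x)|\le\delta\|\nu\|+\text{negligible}.$$

*Proof.* Suppose $\operatorname{supp}\nu\subseteq[-U,U]$. Take a sufficiently large $q=\mathrm{polylog}$, and let $V_0,\dots,V_q$ be independent and uniform on $[0,1)$. Let $\nu_h$ be the image of $\nu$ under the random map
$$y\mapsto Y_h=\lfloor y/h+V_1+\dots+V_q\rfloor.$$
The randomness only defines $\nu_h$; the algorithm does not sample.

*Point masses of $\nu_h$.* We have $\nu_h(z)=\sum_y\nu(y)\beta(z-y/h)$, where $\beta$ is the density of $V_1+\dots+V_q-V_0$. Its transform satisfies $|\hat\beta(t)|\le(\pi|t|)^{-q-1}$. Poisson summation gives
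$$\hat\nu_h(t)=\sum_{m\in\mathbb Z}\hat\beta(t+m)\,\hat\nu\Big(\frac{t+m}h\Big)=\hat\beta(\langle t\rangle)\,\hat\nu(\langle t\rangle/h)+O\big((2/\pi)^q\|\nu\|\big).$$
Thus Lemma 3 applies to $\nu_h$ with negligible $\tau$.

*From point masses to prefixes.* Let $D$ be an independent binomial variable with parameters $(q,1/2)$. Separating the first binary digit of each $V_i$ shows that $Y_{2h}$ has the law of $\lfloor(Y_h+D)/2\rfloor$. This is the refinement identity for B-splines. It gives
$$\nu_{2h}^{\le}(z)=\mathbb E\,\nu_h^{\le}(2z+1-D).$$
Consequently $\nu_h^{\le}(x)-\nu_{2h}^{\le}(\lfloor x/2\rfloor)$ is a linear combination of $\nu_h(x-q+1),\dots,\nu_h(x+1)$ with known coefficients in $[-1,1]$.

At the finest scale, $\nu^{\le}(x)=\nu_{1/q}^{\le}(qx+q-1)$. Once $h>U$, the measure $\nu_h$ is supported on $[-1,q]$. Telescoping expresses $\nu^{\le}(x)$ through $O(q)$ point masses at each of $O(\log(qU))$ scales.

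Apply Lemma 3 at every scale with $N=\mathrm{polylog}/\delta$. This answers any batch of $O(1/\delta)$ prefix queries in time $\tilde O(\kappa+1/\delta)$, each with error at most $e_0=\delta\|\nu\|/2+\text{negligible}$.

*Quantiles.* Let $M=\lceil2/\delta\rceil$ and $d=\|\nu\|/M$. Run $M$ binary searches in parallel to find integers $x_1,\dots,x_M$ with
$$\nu^{\le}(x_i-1)\le id+e_0,\qquad \nu^{\le}(x_i)\ge id-e_0.$$
Let $\nu'$ put mass $d$ on each $x_i$. If $x_i\le x$ then $id\le\nu^{\le}(x)+e_0$. If $x_i>x$ then $id\ge\nu^{\le}(x)-e_0$. So the error at every $x$ is at most $d+e_0$. ∎

By Lemma 2, the convolution of two explicit measures with at most $m$ atoms each is accessible at cost $m$. Thus Theorem 4 also computes all representation counts of a sumset $A+B$ within $\delta|A||B|$, deterministically and in time $\tilde O(|A|+|B|+1/\delta)$.

## 4. Subsets with few items

Following the notion of sum-approximation in [GMW], say that $\nu'$ *approximates $\nu$ within $1\pm\delta$* if $(\nu')^{\le}(x)\in(1\pm\delta)\nu^{\le}(x)$ for all $x$. This relation is preserved by addition, positive scaling, and convolution with a fixed measure. Call a measure *moderate* if every positive value of its distribution function is at least $2^{-\mathrm{polylog}}$.

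**Lemma 5.** Given moderate measures $\alpha,\beta$ with at most $m$ atoms each, we can approximate $\alpha*\beta$ within $1\pm\delta$ by a measure with $\tilde O(1/\delta)$ atoms, in time $\tilde O(m+1/\delta)$.

*Proof.* Assume both measures are nonzero. Cut $\alpha$ from left to right into pieces $\alpha_0,\alpha_1,\dots$, splitting atoms where necessary. The piece $\alpha_0$ is the leftmost atom. For $i\ge1$, the piece $\alpha_i$ has mass $2^{i-1}\|\alpha_0\|$, except that the last may be smaller. There are polylog pieces, and
$$\alpha^{\le}(\min\operatorname{supp}\alpha_i)\ge\|\alpha_i\|.$$

Cut $\beta$ in the same way, and let $x_{ij}=\min\operatorname{supp}(\alpha_i*\beta_j)$. For $x\ge x_{ij}$ we then have $(\alpha*\beta)^{\le}(x)\ge\|\alpha_i\|\|\beta_j\|$.

Apply Theorem 4 to each $\alpha_i*\beta_j$ with accuracy $\delta'$, and move any output mass left of $x_{ij}$ to $x_{ij}$. The prefix error is zero for $x<x_{ij}$. For $x\ge x_{ij}$ it is at most $2\delta'(\alpha*\beta)^{\le}(x)$, where moderateness absorbs the negligible term. Take $\delta'=\delta/\mathrm{polylog}$ and add the outputs. ∎

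Let $Z_{R,K}(x)$ count the subsets of $R$ with at most $K$ items and weight at most $x$.

**Proposition 6.** Given a set $R$ of items and $K=\mathrm{polylog}$, in time $\tilde O(n+1/\delta)$ we can compute measures $\rho^+,\rho^-$ on the nonnegative integers, each with $\tilde O(1/\delta)$ atoms, such that for all $x$,
$$|(\rho^+-\rho^-)^{\le}(x)-Z_{R,K}(x)|\le\delta Z_R(x),\qquad(\rho^++\rho^-)^{\le}(x)\le3Z_R(x).$$

*Proof.* Let $R_0$ consist of the $3K^2$ lightest items of $R$, or all of $R$ if it is smaller. Put $R_1=R\setminus R_0$ and $P_j=\sum_{i\in R_1}\mathbf 1_{jw_i}$. Identifying $\mathbf 1_y$ with $X^y$, we have
$$\prod_{i\in R_1}(1+uX^{w_i})=\exp\sum_{j\ge1}\frac{(-1)^{j-1}P_ju^j}{j},\qquad\prod_{i\in R_1}\frac1{1-uX^{w_i}}=\exp\sum_{j\ge1}\frac{P_ju^j}{j}.$$

Define $E_0^+=\mathbf 1_0$, $E_0^-=0$, and for $1\le k\le K$,
$$kE_k^\pm=\sum_{j\le k,\ j\text{ odd}}P_j*E_{k-j}^\pm+\sum_{j\le k,\ j\text{ even}}P_j*E_{k-j}^\mp.$$
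Differentiating the two identities in $u$ shows that $E_k^+-E_k^-$ counts $k$-element subsets of $R_1$ by weight, while $E_k^++E_k^-$ counts $k$-element multisets.

Next insert the items of $R_0$ one at a time, using the simultaneous updates $E_k^\pm\leftarrow E_k^\pm+\mathbf 1_{w_i}*E_{k-1}^\pm$. Let $E^\pm=\sum_{k\le K}E_k^\pm$. Then $(E^+-E^-)^{\le}=Z_{R,K}$. The sum $E^++E^-$ counts multisets of size at most $K$ that repeat no item of $R_0$.

We claim that
$$(E^++E^-)^{\le}(x)\le2Z_R(x).\tag{3}$$
Consider such a multiset of weight at most $x$ with $j$ surplus copies. Replace these copies by an ordered sequence of distinct unused items of $R_0$. The result is a set, and the weight does not increase. There are at least $(3K^2-K)^j\ge(2K^2)^j$ choices.

Conversely, a resulting set has at most $K$ items. It determines the sequence up to $K^j$ possibilities, and the surplus copies up to $K^j$ possibilities. So there are at most $2^{-j}Z_R(x)$ such multisets. Summing over $j$ proves (3).

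All the measures above are moderate, because their atoms are multiples of $1/K!$ and their masses are at most $(n+1)^K$. Perform each convolution with Lemma 5. After each update, compress the result by applying Lemma 5 with $\beta=\mathbf 1_0$.

There are polylog operations, and none involves subtraction. Accuracy $\delta/\mathrm{polylog}$ per operation therefore gives measures $\rho^\pm$ that approximate $E^\pm$ within $1\pm\delta/2$. Both assertions now follow from (3). ∎

## 5. Bernoulli sums inside a window

**Lemma 7.** Let $S=\sum_{i\le n}v_i\xi_i$, where the $v_i$ are short integers and the $\xi_i$ are independent Bernoulli variables with efficiently computable means $p_i\le1/2$. Let $c$ and $b>0$ be short, and suppose $\max_i|v_i|\le\mathrm{polylog}\cdot b$. Then
$$\nu(y)=\Pr[S=y]\,e^{-(y-c)^2/(2b^2)}$$
is accessible at cost $n$.

*Proof.* Put $H=\max(b,\max_i|v_i|)$, $\sigma^2=\sum_ip_iv_i^2$ and $\varphi(t)=\mathbb E\,e(tS)$. We aim for error $O(2^{-Q})$.

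*Step 1: a Fourier series.* By Bernstein's inequality, $|S-\mathbb ES|=O(Q(\sigma+H))$ except with probability $2^{-Q}$. If $|c-\mathbb ES|$ exceeds a large multiple of $Q(\sigma+H)$, then $\|\nu\|=O(2^{-Q})$ and we output zero.

Otherwise choose a short $D=\Theta(Q(\sigma+H))$, with a large constant, so that $|S-c|\le D/2$ except with probability $2^{-Q}$. Periodizing the Gaussian with period $D$ gives
$$\hat\nu(t)=\frac{b\sqrt{2\pi}}D\sum_{|m|\le QD/b}e^{-2\pi^2b^2m^2/D^2}\,e(-mc/D)\,\varphi(t+m/D)+O(2^{-Q}).\tag{4}$$
The coefficients of $\varphi$ in (4) have total absolute value $O(1)$. Divide the range of $m$ into polylog blocks, so that $m/D$ varies by at most $1/(2H)$ within each block.

*Step 2: few terms matter.* Define
$$y_i(t)=p_i(e(tv_i)-1),\qquad P_j(t)=\sum_iy_i(t)^j,$$
$$V(t)=-\operatorname{Re}P_1(t)=2\sum_ip_i\sin^2(\pi tv_i).$$
We have $\varphi=\prod_i(1+y_i)$ and $|1+y_i|^2=1-4p_i(1-p_i)\sin^2(\pi tv_i)$. Since $p_i\le1/2$,
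$$|\varphi|^2\le e^{-V},\qquad\sum_i|y_i|^2\le V.\tag{5}$$
So terms of (4) with $V>2Q$ may be dropped.

Suppose $V(t_1),V(t_2)\le3Q$ and $|t_1-t_2|\le1/(2H)$. The function $\sqrt V$ is even and subadditive, and $|\sin\pi u|\ge2|u|$ for $|u|\le1/2$. Hence
$$8\sigma^2(t_1-t_2)^2\le V(t_1-t_2)\le12Q.$$
Thus $|t_1-t_2|=O(\sqrt Q/(\sigma+H))$. Within one block, all indices $m$ with $V(t+m/D)\le3Q$ therefore lie within $O(Q^{3/2})$ of each other.

*Step 3: finding these terms.* Put $J=10Q$. For $j\le J$, the function $P_j$ is an exponential sum with $\tilde O(n)$ terms and frequencies of size at most $JH$.

Fix a block whose first value of $m/D$ is $\zeta_0$. Taylor expansion approximates $P_j(t+\zeta_0+\zeta)$, for $0\le\zeta\le1/(2H)$, by a polynomial in $\zeta$ of polylog degree, with negligible error. Its coefficients are exponential sums in $t$ with $\tilde O(n)$ terms. Lemma 2 evaluates them at all requested points $t=\langle k\theta\rangle/h$ in time $\tilde O(n+N)$.

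For each such $t$, minimize the resulting approximation to $V$ over the integers $m$ in the block. This takes polylog time, by isolating the real roots of the derivative. Inspect the $O(Q^{3/2})$ indices nearest the minimizer, and keep those whose computed value is at most $5Q/2$. By Step 2, every index with $V\le2Q$ is kept. Every kept index has $V\le3Q$.

*Step 4: evaluating them.* At a kept frequency, write $\varphi=e^{P_1}f(1)$, where
$$f(u)=\prod_i(1+uy_i)e^{-uy_i}=\sum_kf_ku^k.$$
As formal series, $\log f=\sum_{j\ge2}(-1)^{j-1}P_ju^j/j$. So $f_0=1$ and
$$kf_k=\sum_{j=2}^k(-1)^{j-1}P_jf_{k-j}.$$

The inequality $|(1+z)e^{-z}|\le e^{|z|^2/2}$ and (5) give $|f(u)|\le e^{6Q}$ on $|u|=2$. By Cauchy's estimate, $|f_k|\le e^{6Q}2^{-k}$. Thus $f_0+\dots+f_J$ is within $2^{-Q}$ of $f(1)$. Also $|e^{P_1}|\le1$. Each kept term therefore takes polylog time, and the total is $\tilde O(n+N)$. ∎

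## 6. Splitting the items

### 6.1 Exponential tilting

We use the classical change of measure from large-deviation theory. For $\lambda>0$ put
$$z_i=e^{-\lambda w_i},\qquad p_i=\frac{z_i}{1+z_i}\le\frac12,\qquad\mathcal N=e^{\lambda T}\prod_i(1+z_i).$$
Let $\mu$ be the law of a random set $I$ that contains each item $i$ independently with probability $p_i$. Then
$$1/\mu(I)=\mathcal N e^{\lambda(w(I)-T)}.\tag{6}$$
In particular $Z(T)\le\mathcal N$. The *mass* of a set $C$ of items is $p(C)=\sum_{i\in C}p_i$.

**Lemma 8.** In time $\tilde O(n)$ we can find a short $\lambda\in[1/W,\ln W]$ with $Z(T)\ge2^{-O(\ell)}\mathcal N$.

*Proof.* The mean $\mathbb E\,w(I)$ is decreasing and $W^2$-Lipschitz in $\lambda$, and it is at most 1 at $\lambda=\ln W$. Approximate binary search for the value $T-1/2$ therefore finds $\lambda$ such that $\mathbb E\,w(I)\le T$ and either $\lambda=1/W$ or $\mathbb E\,w(I)\ge T-1$.

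By Markov's inequality, $\Pr[w(I)\le T]\ge1/(T+1)\ge1/W$. If $\lambda=1/W$, then (6) gives $Z(T)\ge\mathcal N/(eW)$.

Otherwise we also have $\Pr[w(I)\ge T-1]\ge1/W$. Put $L_0=\ln(4nW^2)$ and take independent samples $I,I'$. With probability at least $1/(2W^2)$, we have $w(I)\le T$ and $w(I')\ge T-1$, and neither set contains an item with $\lambda w_i>L_0$.

Change $I$ into $I'$ one coordinate at a time. On this event, the last set in the sequence with weight at most $T$ has weight at least $T-L_0/\lambda$. Each of the $n+1$ sets in the sequence has law $\mu$. Hence
$$\Pr[T-L_0/\lambda\le w(I)\le T]\ge\frac1{2W^2(n+1)},$$
and (6) finishes the proof. ∎

Fix this $\lambda$, and fix a positive integer $L=O(\ell)$ large enough that
$$100\,n\,e^{-L}\mathcal N\le\varepsilon Z(T).\tag{7}$$

### 6.2 A switching lemma

The next lemma is related to the item-removal arguments of [Dye, FJ]. It allows both removals and insertions.

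**Lemma 9.** Let $C_1,\dots,C_q$ be sets of items, not necessarily distinct, each of mass at least $200q^2L$. Let $s_1,\dots,s_q\in\{\pm1\}$ and $g>0$. Suppose that
$$\sum_js_jw_{i_j}\in[g,2/\lambda]\quad\text{whenever every }i_j\in C_j.$$
Then $Z(T+g)\le16Z(T)$.

*Proof.* For $C\in\{C_1,\dots,C_q\}$ define
$$N_C(I)=|I\cap C|,\qquad M_C(I)=\sum_{i\in C\setminus I}z_i.$$
Under $\mu$, both are sums of independent $[0,1]$-valued variables, and both have mean $p(C)$. Call $I$ *typical* if each of these quantities is within a factor $1\pm1/(8q)$ of its mean.

By the Chernoff bound, $I$ is atypical with probability at most $4qe^{-L}$. Since $q\le n$ and $\lambda g\le2$, equations (6) and (7) show that at most $Z(T)$ atypical sets have weight at most $T+g$.

Start with $\mu$ restricted to the typical sets of weight at most $T+g$. Apply $q$ random steps to the current set $I$:

- If $s_j=1$, remove a uniformly random item of $I\cap C_j$.
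- If $s_j=-1$, insert $i\in C_j\setminus I$ with probability $z_i/M_{C_j}(I)$.

Each step changes every $N_C$ and $M_C$ by at most 1. Since $q\le p(C)/(8q)$, they stay within a factor $1\pm1/(4q)$ of $p(C)$ throughout.

Suppose the current law is at most $a\mu$ pointwise, and the next step uses $C$. Recall that $\mu(J\cup\{i\})=z_i\mu(J)$ for $i\notin J$. The mass arriving at a set $J$ after a removal or an insertion, respectively, is at most
$$\frac{a\mu(J)M_C(J)}{(1-\frac1{4q})p(C)}\qquad\text{or}\qquad\frac{a\mu(J)N_C(J)}{(1-\frac1{4q})p(C)}.$$
For reachable $J$, both are at most $a(1+\frac2{3q})\mu(J)$. The final law is therefore at most $2\mu$.

Every path lowers the weight by an amount in $[g,2/\lambda]$. So it ends at a feasible set, and $1/\mu(\text{start})\le e^2/\mu(\text{end})$. Integrating this inequality over all paths bounds the number of starting sets by $2e^2Z(T)$. Finally, $2e^2+1<16$. ∎

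### 6.3 The decomposition

The following dichotomy is in the spirit of inverse Littlewood–Offord theory [TV], but its proof is elementary.

**Proposition 10.** In time $\tilde O(n)$ we can compute a partition $[n]=R\sqcup B$ and a short $g$ with $\min(1/2,1/\lambda)\le g\le1/\lambda$, such that
$$p(R)\le\mathrm{polylog},\qquad\lambda w_i\le L\ \ (i\in B),\qquad Z(T+g)\le16Z(T).$$
Moreover, the algorithm establishes one of the following.

- **(a)** $1/\lambda\le\mathrm{polylog}\cdot g$.
- **(b)** For a computed short $a\ge1/(2\lambda)$ and integers $m_i\in[0,L]$, the residuals $u_i=w_i-am_i$ satisfy $|u_i|\le4g$ for $i\in B$, and $\sum_{i\in B}p_iu_i^2\le\mathrm{polylog}\cdot g^2$.

*Proof.* It suffices to find $g\in[0,1/\lambda]$ with the other properties. Raising a smaller $g$ to $\min(1/2,1/\lambda)$ preserves them, because the weights are integers.

Write $x_i=\lambda w_i$. Put the items with $x_i>L$ into $R$. Their mass is at most $ne^{-L}\le1$.

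To make the comparisons below exact, one may replace each remaining $p_i$ by a short rational in $[p_i/2,p_i]$. Lemma 9 needs only lower bounds on masses, and our upper bounds change by a factor of at most two.

*Step 1: discard bins of small mass.* Set $q=4L^2$ and $\gamma=1/(4q)$. Divide $[0,L]$ into bins of width $\gamma/(2q)$, and group the items by the bin containing $x_i$. Move every bin of mass less than $200q^2L$ into $R$. This adds polylog mass. Call the set of remaining items $B_0$.

A *combination* is a signed sum of at most $q$ values $x_i$ with $i\in B_0$, allowing repetition. Suppose some combination lies in $[\gamma,1]$. Replacing its terms by other members of their bins changes it by at most $\gamma/2$. Lemma 9 then applies with $g=\gamma/(2\lambda)$.

*Step 2: otherwise the weights are near a lattice.* Suppose no combination has absolute value in $[\gamma,1]$. We claim that for some $a_0\in[1,L]$, every $x_i$ with $i\in B_0$ is within $\gamma$ of $a_0\mathbb Z$.

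If all these $x_i$ are below $\gamma$, take $a_0=1$. Otherwise some $x_i$ lies in $(1,L]$. Let $a_0$ be the smallest value greater than 1 of a combination with at most $2L+1$ terms.

Suppose some $x_i$ is at distance $d\ge\gamma$ from $a_0\mathbb Z$. Then $d\le a_0/2$, and $d$ is a combination with at most $1+L(2L+1)\le q$ terms. Hence $d>1$.

Order its terms so that all partial sums lie in $[-L,L]$, by taking a term of sign opposite to the current sum whenever possible. If there are more than $2L+1$ terms, two partial sums differ by at most 1. The terms between them then sum to less than $\gamma$ in absolute value. Delete those terms, reorder, and repeat.

The value changes by less than $q\gamma=1/4$ in total. We end with a combination of at most $2L+1$ terms whose value lies in $(3/4,\ a_0/2+1/4)$. This value must exceed 1, and it is less than $a_0$. The contradiction proves the claim.

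The algorithm searches a grid of spacing $\gamma/L$ in $[1,L]$ for a number $a_1$ such that every $x_i$, $i\in B_0$, is within $2\gamma$ of $a_1\mathbb Z$. If the search fails, the claim shows that some combination lies in $[\gamma,1]$. We then return $B=B_0$ and $g=\gamma/(2\lambda)$, and (a) holds.

*Step 3: center the residuals.* Suppose $a_1$ is found. Let $m_i\in[0,L]$ be the integer nearest to $x_i/a_1$. Let $a$ be a $p$-weighted median of the ratios $w_i/m_i$ over $i\in B_0$ with $m_i\ge1$. If there are no such items, put $a=1/\lambda$.

When such items exist, $|\lambda a-a_1|\le2\gamma$. In either case $a\ge1/(2\lambda)$, and the residuals $u_i=w_i-am_i$ satisfy
$$\lambda|u_i|\le2\gamma(1+L)\le1/(4L).\tag{8}$$
Every nonzero $|u_i|$ lies in $[1/L,W]$, since the median has denominator at most $L$.

Classify the items of $B_0$ by $m_i$, the sign of $u_i$, and the dyadic range of $|u_i|$. There are at most $c=O(L\ell)$ classes. Each class $C$ has a common multiplier $m_C$ and a number $D_C\ge0$ with $D_C\le|u_i|\le2D_C$ on $C$.

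Put $A=1600cL^3$. Move the classes of mass less than $A$ into $R$, and let $B$ be the rest. If all residuals in $B$ vanish, then (b) holds with $g=0$. Otherwise choose a class $C\subseteq B$ maximizing $p(C)D_C^2$.

*Step 4: switch at the dominant scale.* We define a *move* consisting of at most $2L$ removals and insertions.

- If $m_C=0$, remove one item of $C$, and put $d=D_C$.
- Suppose $m_C\ge1$ and the residuals in $C$ are positive. By the median property, some class $C'\subseteq B_0$ has $m_{C'}\ge1$, nonpositive residuals, and $p(C')\ge p(C)/(2c)$. Remove $m_{C'}$ items of $C$ and insert $m_C$ items of $C'$. Put $d=m_{C'}D_C+m_CD_{C'}$.
- If the residuals in $C$ are negative, choose $C'$ with nonnegative residuals instead, and exchange removals with insertions.

The multiples of $a$ cancel, so a move lowers the weight by an amount in $[d,2d]$. By (8), $D_C\le d\le1/(2\lambda)$. Let
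$$r=\Big\lfloor\min\Big(\sqrt{p(C)/A},\ \frac1{\lambda d}\Big)\Big\rfloor\ge1,\qquad g=rd\le1/\lambda.$$
Repeating the move $r$ times takes at most $2Lr$ steps. Each class used has mass at least $Ar^2/(2c)=200(2Lr)^2L$. Lemma 9 therefore gives $Z(T+g)\le16Z(T)$.

If the second term attains the minimum, then $g\ge1/(2\lambda)$, and (a) holds. Otherwise $p(C)D_C^2\le4Ag^2$. By the choice of $C$, the same bound holds for every class in $B$. Each of these classes has mass at least $A$, so $|u_i|\le4g$ on $B$. Also $\sum_{i\in B}p_iu_i^2\le16cAg^2$. This is (b). ∎

## 7. The algorithm

Let $S=w(I\cap B)$ with $I\sim\mu$, and let $\Pi_B=\prod_{i\in B}(1+z_i)$. Define
$$G(x)=\mathbb E\big[e^{\lambda(S-x)};\,S\le x\big]=\frac{Z_B(x)}{\Pi_Be^{\lambda x}},$$
$$G^+(x)=\mathbb E\big[e^{\lambda(S-x)};\,S\le x+g\big]=\frac{Z_B(x+g)}{\Pi_Be^{\lambda x}}.$$

**Proposition 11.** Let $\Lambda=\mathrm{polylog}$. After preprocessing in time $\tilde O(n+1/\delta)$, we can estimate $G(x)$ for any integer $x\in[T-\Lambda/\lambda,T]$ in polylog time, with error at most $\delta G^+(x)+\text{negligible}$.

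*Proof.* Take a sufficiently large $Q=\mathrm{polylog}$ and put $b=g/(4Q)$. Divide the line into cells $[c,c+b)$, and associate with each cell the measure
$$\nu_c(y)=\Pr[S=y]\,e^{-(y-c)^2/(2b^2)}.$$
Values of $S$ outside $\mathcal W=[T-(\Lambda+Q)/\lambda,\,T]$ contribute at most $e^{-Q}$ to $G(x)$.

We first find polylog cells that cover $\mathcal W$ up to negligible probability. We also show that each of their measures $\nu_c$ is within negligible total variation of a measure accessible at cost $n$.

*Case (a).* The whole of $\mathcal W$ meets only polylog cells. Since $w_i\le L/\lambda\le\mathrm{polylog}\cdot b$ on $B$, Lemma 7 applies directly.

*Case (b).* Write $S=aM+U$, where $M$ and $U$ are the sums of $m_i$ and $u_i$ over $I\cap B$. By Bernstein's inequality, there is a $\Delta$ with $\max(1,g)\le\Delta\le\mathrm{polylog}\cdot g$ such that $|U-\mathbb EU|\le\Delta$ except with probability $2^{-Q}$.

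If $a\le10\Delta$, then $1/\lambda\le2a\le\mathrm{polylog}\cdot g$, and we proceed as in case (a). Otherwise, cover the part of $\mathcal W$ within distance $\Delta$ of $a\mathbb Z+\mathbb EU$. Since $a\ge1/(2\lambda)$, polylog cells suffice. Each has $|c-am-\mathbb EU|\le2\Delta$ for some integer $m$.

We now shrink the empty gaps in the lattice. Let $t=\lfloor a-10\Delta\rfloor$ and
$$v_i=w_i-tm_i=(a-t)m_i+u_i.$$
These are integers of size at most $\mathrm{polylog}\cdot b$. Their random sum is $S'=S-tM$.

Suppose $|U-\mathbb EU|\le\Delta$. If $M=m$, then $S=S'+tm$. If $M\ne m$, then both $S$ and $S'+tm$ are at least $7\Delta$ away from $c$, where the Gaussian factor is negligible. So $\nu_c$ is negligibly close to the corresponding windowed law of $S'+tm$. That measure is accessible by Lemma 7, applied to $S'$ with center $c-tm$ and followed by a shift.

*Answering queries.* For every selected cell, apply Theorem 4 with accuracy $\delta'$ to obtain an approximation $\nu_c'$. The cell contributes $\sum_yf(y)\nu_c(y)$ to $G(x)$, where
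$$f(y)=e^{\lambda(y-x)}e^{(y-c)^2/(2b^2)}\quad\text{for }c\le y<c+b,\ y\le x,$$
and $f=0$ elsewhere. We use $\nu_c'$ in place of $\nu_c$. With stored prefix sums, this takes polylog time per query.

Cells with $c>x$ give no error. For $c\le x$, the function $f$ increases on its support and has total variation at most $6e^{\lambda(c-x)}$. Summation by parts bounds the error by
$$6e^{\lambda(c-x)}\delta'\|\nu_c\|+\text{negligible}.$$
Now $\|\nu_c\|\le\Pr[|S-c|\le g]+\text{negligible}$. Since $\lambda g\le1$ and $c\le x$,
$$e^{\lambda(c-x)}\Pr[|S-c|\le g]\le e\,G^+(x).$$
Summing over the cells and taking $\delta'=\delta/\mathrm{polylog}$ proves the proposition. ∎

**Proof of Theorem 1.** Put $\delta=\varepsilon/100$. Compute $\lambda$ by Lemma 8 and $R,B,g$ by Proposition 10. Choose a polylog integer $K\ge6p(R)+2L$.

By the Chernoff bound, $\Pr[|I\cap R|>K]\le2^{-K}\le e^{-L}$. By (6) and (7), at most $\delta Z(T)$ feasible sets use more than $K$ items of $R$. The number of remaining feasible sets is $\sum_{J\subseteq B}Z_{R,K}(T-w(J))$.

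Compute $\rho^\pm$ by Proposition 6. Write $\rho=\rho^+-\rho^-$ and $\bar\rho=\rho^++\rho^-$, and consider
$$Y=\sum_{J\subseteq B}\rho^{\le}(T-w(J))=\Pi_Be^{\lambda T}\sum_{y\ge0}\rho(y)e^{-\lambda y}G(T-y).\tag{9}$$
Since $\sum_{J\subseteq B}Z_R(T-w(J))=Z(T)$, Proposition 6 gives $|Y-Z(T)|\le2\delta Z(T)$.

We evaluate the last sum in (9), which has $\tilde O(1/\varepsilon)$ terms. Note that
$$G\le1,\qquad\|\bar\rho\|\le2^{\mathrm{polylog}},\qquad\Pi_Be^{\lambda T}\le\mathcal N\le e^LZ(T).$$
So for a suitable $\Lambda=\mathrm{polylog}$, dropping the terms with $\lambda y>\Lambda$ changes (9) by at most $\delta Z(T)$.

Estimate the other terms by Proposition 11. By the same three bounds, its negligible errors can be made to contribute at most $\delta Z(T)$. Its main errors contribute at most
$$\delta\sum_y\bar\rho(y)Z_B(T+g-y)=\delta\sum_{J\subseteq B}\bar\rho^{\le}(T+g-w(J))\le3\delta Z(T+g)\le48\delta Z(T).$$

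The total error is at most $52\delta Z(T)$. Finally, compute the prefactor $\Pi_Be^{\lambda T}$ through its logarithm, with negligible relative error. The output lies in $(1\pm\varepsilon)Z(T)$. Every step is deterministic, and the total time is $\tilde O(n+1/\varepsilon)$. ∎
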